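\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newtheorem{notation}{Notation}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\gon}{Gon}
\DeclareMathOperator{\ord}{ord}

\title{A sharp lower bound for the gonality of $X_1(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu(N)$ be the degree of $X_1(N)$ over the $j$-line. We prove that the
$\Q$-gonality of $X_1(N)$ is at least $\mu(N)/60$ whenever $144\nmid N$.
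For a multiple $N$ of $25$, the gonality equals $\mu(N)/60$ if and only if
$144\nmid N$. This gives its exact value for infinitely many $N$.
We also find all $N$ for which $X_1(N)$ has infinitely many points of degree $10$,
and do the same in degrees $11$ and $12$ apart from one level in each.
\end{abstract}

\section{Introduction}

\begin{notation}
Curves are smooth, projective and geometrically irreducible, and $\gon_K(C)$ is the
least degree of a non-constant function in $K(C)$. We write $\mu(N)$ for the index of
the image of $\Gamma_1(N)$ in ${\rm PSL}_2(\Z)$. For $N\ge 3$,
\[ \mu(N)=\tfrac12N^2\prod_{p\mid N}(1-p^{-2})\ >\ 0.3\,N^2 . \]
\end{notation}

Derickx and van Hoeij \cite{DvH} computed $\gon_\Q(X_1(N))$ for $N\le40$ and gave upper
bounds for $N\le250$. To our knowledge, the only exact value found since is
$\gon_\Q(X_1(42))=12$, due to Maiti \cite{Mai}. These lower bounds, and those of Najman and
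Varivoda \cite{NV} for several other levels, come from searches through Riemann--Roch spaces
over finite fields. For general $N$ there is the bound of Abramovich \cite{Abr},
with the constant of Kim and Sarnak \cite{KS}:
\begin{equation}\label{abr}
\gon_\C(X_1(N))\ \ge\ \frac{325}{2^{15}}\,\mu(N)\ \approx\ \frac{\mu(N)}{100.8}.
\end{equation}
Selberg's eigenvalue conjecture would replace $100.8$ by $96$, see \cite[Section~3]{DS}.
The largest ratio $\mu(N)/\deg(f)$ in the data of \cite[Section~4]{DvH} is $60$, and it
occurs at the multiples of $25$. Our main result explains this number.

\begin{theorem}\label{main}
Let $N\ge1$.
\begin{enumerate}
\item If $144\nmid N$ then $\gon_\Q(X_1(N))\ge\mu(N)/60$.
\item If $25\mid N$ then $\gon_\Q(X_1(N))=\mu(N)/60$ if and only if $144\nmid N$.
For the remaining multiples of $25$, i.e.\ for $3600\mid N$, the gonality is at most
$11\mu(N)/720$.
\item If $3600\nmid N$ then $\gon_\Q(X_1(N))\ge\mu(N)/78$.
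\end{enumerate}
If $6\nmid N$ then item~1 holds over $\C$ as well.
\end{theorem}

So the constant in item~1 is optimal, and its hypothesis can not be dropped.
Table~1 lists ten upper bounds from \cite{DvH} that are now known to be exact.
The entry $N=54$ comes from a refinement in Section~\ref{pM}.

\begin{center}
{\bf Table 1:} New values of $\gon_\Q(X_1(N))$ with $N\le250$.\\[3pt]
\begin{tabular}{|c|c|c|c|c|c|c|c|c|c|c|}
\hline
$N$ & 50&54&75&100&125&150&175&200&225&250\\
gon $=$ & 15&18&40&60&125&120&240&240&360&375\\ \hline
\end{tabular}
\end{center}

The proof of Theorem~\ref{main} needs no computer search. It has three parts:
\begin{itemize}
\item Upper bounds, from the Rogers--Ramanujan functions (Section~\ref{upper}).
\item A lower bound for $9\nmid N$, by reduction modulo $3$ (Section~\ref{pM}).
\item A lower bound for $16\nmid N$, by reduction modulo $2$ (Section~\ref{8M}).
\end{itemize}
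Bounding gonalities by counting supersingular points is an idea of Ogg \cite{Ogg}.
Twisting by a diamond operator to make these points rational is also known, see
\cite{BGGP,Poo}. We combine this with the comparison of a function and its Frobenius
pull-back, which is the simplest case of the method of St\"ohr and Voloch \cite{SV}.
At a prime of good reduction the resulting argument is very short.
The main work is to keep the same constant when the reduction is bad.

In Section~\ref{points} we turn to the levels $N$ for which $X_1(N)$ has infinitely many
points of degree $d$. These were determined for $5\le d\le8$ in \cite{DvH} and for $d=9$ in
\cite{NV}. Theorem~\ref{deg} treats $d=10,11,12$, except for the pairs
$(N,d)=(33,11)$ and $(37,12)$.

\section{Upper bounds from the Rogers--Ramanujan functions}\label{upper}

If $N\mid N'$ then $X_1(N')\to X_1(N)$ has degree $\mu(N')/\mu(N)$. Pulling back functions gives
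\begin{equation}\label{pull}
\frac{\gon_K(X_1(N'))}{\mu(N')}\ \le\ \frac{\gon_K(X_1(N))}{\mu(N)}\qquad (K=\Q \text{ or } \C).
\end{equation}

\begin{prop}\label{up}
If $25\mid N$ then $\gon_\Q(X_1(N))\le\mu(N)/60$.
If $3600\mid N$ then $\gon_\Q(X_1(N))\le11\mu(N)/720$.
\end{prop}

\begin{proof}
By (\ref{pull}) it suffices to treat $N=25$ and $N=3600$. We have $\mu(25)=300$, and
$X_1(25)$ has a function of degree $5$ over $\Q$ by \cite[Section~2.2]{DvH}.

For $N=3600$, put $q=e^{2\pi iz}$ and
\[ g(z)=q^{-1/60}\prod_{i\equiv\pm1\ (5)}(1-q^i)^{-1},\qquad
   h(z)=q^{11/60}\prod_{i\equiv\pm2\ (5)}(1-q^i)^{-1}. \]
Up to constants these are reciprocals of Siegel functions evaluated at $5z$, so they are
invariant under some congruence subgroup \cite{KL}. Their span is stable under
${\rm SL}_2(\Z)$, see \cite[Section~II.3]{Zag}. The kernel of this action is a normal
congruence subgroup containing $-1$ and $z\mapsto z+60$. By Wohlfahrt's theorem \cite{Woh}
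it contains $\Gamma(60)$.

So $g$ is a modular unit on $X(60)$. Each $g\circ\gamma$ with $\gamma\in{\rm SL}_2(\Z)$ is a
linear combination of $g$ and $h$, so $g$ has order $-1$ or $11$ at each cusp.
Its divisor has degree $0$, so the poles make up $11/12$ of the cusps.
All cusps have width $60$, hence $\deg(g)=\frac{11}{720}\deg(j)$ on $X(60)$.

Conjugation by $z\mapsto60z$ takes $\Gamma_1(3600)$ into $\Gamma(60)$ and preserves covolumes.
So $g(60z)$ is a function of degree $11\mu(3600)/720$ on $X_1(3600)$.
It lies in $\Z((q))$, so it is defined over $\Q$ on the model that classifies embeddings
of the group of $3600$-th roots of unity in an elliptic curve.
Dividing by the image of the embedding gives a $\Q$-isomorphism from that model to $X_1(3600)$.
\end{proof}

\section{Lower bound for the gonality}\label{lower}

Fix a prime $p$ and an integer $M\ge5$ with $p\nmid M$. Let $k=\overline{\F}_p$, and let
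$\phi$ be Euler's function.

\subsection{Supersingular points}\label{ss}

Let $C_0=X_1(M)_k$ and let $\Sigma\subset C_0(k)$ be the set of supersingular points.
The Hasse invariant has weight $p-1$ and simple zeros \cite[Section~12.4]{KM}, so
\[ n:=\#\Sigma=(p-1)\mu(M)/12. \]
For $b\ge0$, let $C_b$ be the curve over $k$ whose general point is a triple $(E,P,Q)$,
where $P,Q\in E(k)$ have exact orders $p^b$ and $M$. We use these facts about Igusa
curves \cite[Chapter~12]{KM}:
\begin{itemize}
\item $C_b\to C_0$ has degree $\phi(p^b)p^b$, and has one point above each $s\in\Sigma$.
We call that point $s$ as well.
\item The group $(\Z/p^b\Z)^*$ acts faithfully on $C_b$ by $P\mapsto aP$, with fixed field
$k(C_0)^{1/p^b}$.
\end{itemize}
The maps $P\mapsto pP$ make the $C_b$ into a tower. Let $\Omega$ be the perfect closure of
$\bigcup_bk(C_b)$. The valuation of $k(C_0)$ at $s\in\Sigma$ has a unique extension $v_s$ to
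$\Omega$. If $\psi\in\Omega$ lies in the function field of a degree $m$ cover of $C_0$
inside $\Omega$, put $|\psi|=\deg(\psi)/m$. This does not depend on the cover, and it is $0$
for constants. If $v_s(\psi)\ge0$, put
\[ e_s(\psi)=v_s(\psi-\psi(s)). \]

Each $C_b$ is defined over $\F_p$, so it has a Frobenius $k$-endomorphism $F$ of degree $p$.
Let $\langle p\rangle$ be the automorphism $Q\mapsto pQ$ and put
\[ \pi=\langle p\rangle^{-1}\circ F^2 . \]
On a supersingular elliptic curve, the Frobenius isogeny of degree $p^2$ is multiplication by
$p$ followed by an isomorphism. So $\pi$ fixes every $s\in\Sigma$. It induces a $k$-linear
automorphism $\pi^*$ of $\Omega$, which commutes with the maps $P\mapsto aP$ and multiplies
both $|\cdot|$ and $v_s$ by $p^2$.

\begin{lemma}\label{count}
Let $\psi,\psi'\in\Omega$ have no poles in $\Sigma$.
\begin{enumerate}
\item[(a)] If $\psi\ne\psi'$ then $|\psi|+|\psi'|\ge\sum_{s\in\Sigma}v_s(\psi-\psi')$.
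\item[(b)] If $\psi$ is not constant then $(p^2+1)|\psi|\ge\sum_{s\in\Sigma}e_s(\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), compare the number of zeros of $\psi-\psi'$ with its number of poles.
For (b), take $\psi'=\pi^*\psi$. It differs from $\psi$ because $|\psi'|=p^2|\psi|$.
It has the same value at $s$, and $e_s(\psi')=p^2e_s(\psi)$, so $v_s(\psi-\psi')=e_s(\psi)$.
\end{proof}

A M\"obius transformation moves the poles of any non-constant function away from $\Sigma$.
Gonality does not increase under good reduction \cite{Frey,Poo}, so (b) gives
\begin{equation}\label{goodred}
\gon_\C(X_1(M))\ \ge\ \gon_k(C_0)\ \ge\ \frac{n}{p^2+1}=\frac{p-1}{12(p^2+1)}\,\mu(M).
\end{equation}
The last coefficient is $1/60$ for $p=2$ and $p=3$, and $1/78$ for $p=5$.

\subsection{Reducing a function at a prime dividing the level}\label{model}

Let $W$ be the ring of Witt vectors of $k$ and $K$ its fraction field. Let $r\ge1$, and let
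$\X/W$ be the normalization of the $j$-line in the function field of $X_1(p^rM)_K$.
Away from the cusps it classifies triples $(E,P,Q)$, with $P$ a point of order $p^r$ in the
sense of Drinfeld. Katz and Mazur \cite[Sections~5.1, 5.3 and~13.5]{KM} proved the following.
\begin{itemize}
\item Away from the cusps, $\X$ is regular and its special fibre is
$\sum_{b=0}^r\phi(p^{r-b})\,C_b$.
\item Above each $s\in\Sigma$ there is one point of $\X$, again called $s$, and all $C_b$ pass
through it.
\item The maximal ideal $\m_s$ of the completed local ring is $(x,u)$. Here $x$ is the
coordinate of $P$ in the formal group, and $u$ is pulled back from a parameter on $X_1(M)_W$.
\item On $C_0$ we have $x=0$. On $C_b$ with $b\ge1$ the function $x$ is a uniformizer,
so $u=U_b(x)$ for a power series $U_b$ of order $\phi(p^b)p^b$.
\end{itemize}

Let $f$ be a non-constant function of degree $d$ on $X_1(p^rM)_K$. We view it as a rational
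map $\X\dashrightarrow\P^1_W$, and write $\psi_b$ for its restriction to $C_b$.
We may assume that
\begin{center}
$\psi_r$ is not constant, \ and \ $\psi_b(s)\ne\infty$ for all $b$ and all $s\in\Sigma$.
\end{center}
Indeed, take a $W$-basis $f_1,f_2$ of $\{v\in K+Kf\mid\ord_{C_r}(v)\ge0\}$.
Since $\ord_{C_r}(p)=1$, the restrictions of $f_1,f_2$ to $C_r$ are linearly independent over $k$.
Replace $f$ by $f_1/f_2$, and then apply a suitable element of ${\rm PGL}_2(W)$.

\begin{lemma}\label{degree}
Let $\X'$ be the blow-up of $\X$ in a subset of $\Sigma$. Let $z_1,\ldots,z_t$ be distinct closed
points of $\X'$ above $\Sigma$ where the map $f$ is not defined, and suppose that
$p\in\m_{z_i}^{\nu_i}$. Then
\[ d\ \ge\ \sum_{b=0}^r\phi(p^{r-b})\,\phi(p^b)\,p^b\,|\psi_b|\ +\ \sum_{i=1}^t\nu_i . \]
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the normalization of the closure of the graph of $f$ in $\X'\times\P^1_W$.
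By flatness, $d=\sum_C\ord_C(p)\deg(f|_C)$, where $C$ runs through the components of the special
fibre of $\mathcal Y$. The $C_b$ give the first sum. By Zariski's main theorem, the fibre of the
graph above $z_i$ is all of $\P^1_k$. So $f$ is non-constant on some component $C$ above $z_i$,
and $\ord_C(p)\ge\nu_i$.
\end{proof}

Call $s\in\Sigma$ {\em good} if $f$ is defined at $s\in\X$, and let $n_0$ be the number of good
points. At a good point all $\psi_b$ take the same value.

\subsection{The case $N=pM$}\label{pM}

\begin{prop}\label{r1}
We have
\[ \gon_\Q(X_1(pM))\ \ge\ \frac{p^2-1}{p^2+1}\,n\ =\ \frac{p-1}{12(p^2+1)}\,\mu(pM). \]
For $p=2$ the gonality is also at least $\min(2n/3,\ 3\lceil n/5\rceil)$.
\end{prop}

\begin{proof}
Take $r=1$. The special fibre is $C_1+(p-1)C_0$, so $p\in\m_s^p$. Put $\chi=\pi^*\psi_1$.
Lemma~\ref{degree} gives
\[ d\ge S+p(n-n_0),\qquad\text{where}\quad S=\tfrac{p-1}{p}|\chi|+(p-1)|\psi_0|. \]
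It suffices to show that $S\ge\frac{p^2-1}{p^2+1}n_0$.
Note that $e_s(\psi_1)\ge\frac1{p(p-1)}$, so $e_s(\chi)\ge\frac p{p-1}>1$.
\begin{itemize}
\item If $\psi_0$ is constant then Lemma~\ref{count}(a) gives $|\chi|\ge\frac p{p-1}n_0$,
so $S\ge n_0$.
\item If $\psi_0$ is not constant and $\psi_0\ne\chi$ then $|\chi|+|\psi_0|\ge n_0$ and
$|\psi_0|\ge n_0/(p^2+1)$. Hence
\[ S=\tfrac{p-1}p\bigl(|\chi|+|\psi_0|\bigr)+\tfrac{(p-1)^2}p|\psi_0|\ \ge\ \tfrac{p^2-1}{p^2+1}\,n_0 . \]
\item If $\psi_0=\chi$ then $\psi_1$ is invariant under $(\Z/p\Z)^*$, so it lies in
$k(C_0)^{1/p}$. Then $e_s(\chi)\ge p$, so $|\chi|\ge pn/(p^2+1)$ by Lemma~\ref{count}(b).
Now use $S=\frac{p^2-1}p|\chi|$.
\end{itemize}

Let $p=2$, so that $S=2|\psi_1|+|\psi_0|$. If $\psi_0\notin\{\psi_1,\chi\}$ then
$|\psi_1|+|\psi_0|\ge n_0/2$ and $4|\psi_1|+|\psi_0|\ge n_0$. This gives $S\ge2n_0/3$ and
$d\ge2n/3$. Otherwise $S$ is three times the degree on $C_0$ of $\psi_0$ (if $\psi_0=\psi_1$)
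or of $\psi_1^2$ (if $\psi_0=\chi$), and (\ref{goodred}) applies.
\end{proof}

For $p=2$ and $M=27$ we have $n=27$, so $\gon_\Q(X_1(54))\ge18$. This matches the upper bound
in \cite[Table~1]{DvH}. For $M=21$ we get $\gon_\Q(X_1(42))\ge11$.

\subsection{The case $N=8M$}\label{8M}

Now let $p=2$ and $r=3$, so that $\mu(8M)=48\mu(M)=576n$.

\begin{prop}\label{r3}
We have $\gon_\Q(X_1(8M))\ge48n/5=\mu(8M)/60$. The inequality is strict for $M=11$.
\end{prop}

\noindent{\bf Overview of the proof of Proposition~\ref{r3}:}
We first reduce to an inequality for $\psi_0,\ldots,\psi_3$ and collect their expansions at the
supersingular points. We then distinguish three cases, according to the stabilizer of $\psi_3$
in $(\Z/8\Z)^*$. If $\psi_3$ is moved by a diamond operator, the wild ramification of $C_3$
makes its degree large. If it is not, we compare $\pi^*\psi_3$ with $\psi_2$.

\subsubsection{The inequality to be proved}

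The special fibre is $C_3+C_2+2C_1+4C_0$, so $2\in\m_s^8$. The series $U_3,U_2,U_1$ have orders
$32,8,2$. Thus $v_s(x)=\frac1{32},\frac18,\frac12$ on $C_3,C_2,C_1$ respectively.

In the blow-up at $s$, the curves $C_1,C_2,C_3$ meet the exceptional curve in the same point $s'$,
which has parameters $x$ and $u/x$. The exceptional curve has multiplicity $8$, so
$2\in\m_{s'}^{12}$. A point $s$ that is not good is called {\em fair} if $f$ is defined at $s'$,
and {\em bad} otherwise. Let $n_1$ and $n_2$ be the numbers of fair and bad points.
Blow up the bad points and apply Lemma~\ref{degree}:
\begin{equation}\label{dS}
d\ge4S+8n_1+12n_2,\qquad\text{where}\quad S=8|\psi_3|+2|\psi_2|+|\psi_1|+|\psi_0|.
\end{equation}
So it suffices to prove
\begin{equation}\label{goal}
S\ \ge\ \tfrac{12}5n_0+\tfrac25n_1 .
\end{equation}

\subsubsection{Local expansions}

At a good point, $f-\psi_3(s)$ is represented modulo $2$ by a series $G\in k[[x,u]]$ without
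constant term. We obtain $\psi_b-\psi_b(s)$ by substituting $u=U_b(x)$, or $x=0$ if $b=0$.
With $G_0=G(x,0)$,
\begin{equation}\label{glue}
\psi_3-\psi_3(s)\equiv G_0 \bmod x^{32},\qquad \psi_2-\psi_2(s)\equiv G_0\bmod x^8 .
\end{equation}
If $\psi_0$ and $\psi_1$ are constant then $x(u-U_1)$ divides $G$, so $x^3\mid G_0$.
If $\psi_2$ is constant as well then $x^{11}\mid G_0$.

At a fair point, $f$ is represented modulo $2$ by a series in $x$ and $u/x$. Hence
\begin{equation}\label{fair}
\psi_1(s)=\psi_2(s)=\psi_3(s),\qquad\text{and}\quad\psi_2\equiv\psi_3\bmod x^7
\ \text{ as series in } x .
\end{equation}

Let $\sigma$ and $\tau$ be the involutions $P\mapsto5P$ and $P\mapsto-P$. They generate
$(\Z/8\Z)^*$ and fix $u$. The differences $\sigma x-x$ and $\tau x-x$ have the same orders as the
coordinates of $4P$ and $2P$. Modulo $2$, doubling in the formal group has the form
$[2](T)=\alpha uT^2+\beta T^4$ with $\alpha,\beta\in k[[u,T]]$ and $\beta$ a unit.
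So $\tau x-x$ has order $4$ on $C_3$ and on $C_2$, and $\sigma x-x$ has order $16$ on $C_3$.
Write $i_2$ for the largest power of $2$ dividing $i\ge1$. Then
\begin{equation}\label{orders}
\ord_s(\sigma x^i-x^i)=i+15\,i_2\ \text{ on }C_3,\qquad
\ord_s(\tau x^i-x^i)=i+3\,i_2\ \text{ on }C_3\text{ and }C_2 .
\end{equation}
For $\rho\in\{\sigma,\tau\}$, Lemma~\ref{count}(a) gives
\begin{align}
8|\psi_3|&\ge\tfrac18\sum_s\ord_s(\rho\psi_3-\psi_3)&&\text{if }\rho\psi_3\ne\psi_3,\label{A3}\\
2|\psi_2|&\ge\tfrac18\sum_s\ord_s(\tau\psi_2-\psi_2)&&\text{if }\tau\psi_2\ne\psi_2,\label{A2}
\end{align}
with orders taken on $C_3$ and $C_2$ respectively.

\begin{lemma}\label{triple}
Suppose that $e_s(\psi_2)\ge e/2$ and $e_s(\psi_1),e_s(\psi_0)\ge e$ at all good points.
Then either $2|\psi_2|+|\psi_1|+|\psi_0|\ge en_0$, or $\psi_2=\psi_1=\psi_0$.
\end{lemma}

\begin{proof}
If $\psi_1\ne\psi_0$, apply Lemma~\ref{count}(a) to $\psi_1,\psi_0$.
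If $\psi_1=\psi_0\ne\psi_2$, apply it to $\psi_2,\psi_0$ and multiply by $2$.
\end{proof}

\subsubsection{Case 1: $\sigma\psi_3\ne\psi_3$}

By (\ref{orders}) and (\ref{A3}) we have $8|\psi_3|\ge2n$.
If $\tau\psi_2\ne\psi_2$ then (\ref{A2}) gives $2|\psi_2|\ge n/2$, so $S\ge\frac52n$.

Let $\tau\psi_2=\psi_2$. Then $e_s(\psi_2)\ge\frac14$, and Lemma~\ref{triple} applies with
$e=\frac12$. So $S\ge2n+\frac12n_0$, unless $\psi_2=\psi_1=\psi_0$.
If this common function is not constant then $4|\psi_0|\ge\frac45n$ by Lemma~\ref{count}(b),
so $S\ge\frac{14}5n$. If it is constant then $x^{11}\mid G_0$ at the good points.
There $\sigma\psi_3-\psi_3$ has order at least $26$, so $S\ge\frac{13}4n_0+2n_1$.
This proves (\ref{goal}) in Case~1.

\medskip
From now on $\sigma\psi_3=\psi_3$. At each $s\in\Sigma$ the function $\psi_3$ is then a series in
$x\cdot\sigma x=x^2+O(x^{17})$, so it has no terms of odd degree below $17$.
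At good points the same holds for $G_0$, and therefore $e_s(\psi_1)\ge1$.
Use Lemma~\ref{count}(a) if $\psi_1\ne\psi_0$, and (b) if $\psi_1=\psi_0$. We find:
\begin{equation}\label{R}
|\psi_1|+|\psi_0|\ge\tfrac25n_0,\quad\text{unless $\psi_1$ and $\psi_0$ are both constant.}
\end{equation}

\subsubsection{Case 2: $\sigma\psi_3=\psi_3$ and $\tau\psi_3\ne\psi_3$}

By (\ref{orders}), $\tau\psi_3-\psi_3$ has order at least $8$ at every $s\in\Sigma$.
At a good point, its order is at least
\[ 12\ \text{ if } x^3\mid G_0,\qquad 16\ \text{ if }x^8\mid G_0,\qquad 20\ \text{ if }x^{11}\mid G_0 . \]
Let $c$ be the coefficient of $x^2$ in $G_0$. On $C_2$ the function $u$ has order $8$ and is
fixed by $\tau$, so at a good point
\begin{equation}\label{tau2}
\tau\psi_2-\psi_2\equiv c\,(\tau x-x)^2\bmod x^{12}.
\end{equation}

Suppose first that $\tau\psi_2\ne\psi_2$. Then (\ref{A3}), (\ref{A2}) and (\ref{tau2}) give
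$8|\psi_3|+2|\psi_2|\ge2n_0+n_1$. Adding (\ref{R}) gives (\ref{goal}), unless $\psi_1$ and
$\psi_0$ are constant. In that case $c=0$ at each good point. Both differences then have order at
least $12$ there, and $S\ge3n_0+n_1$.

Suppose next that $\tau\psi_2=\psi_2$. By (\ref{tau2}), $c=0$ and hence $x^4\mid G_0$ at each good
point. So $8|\psi_3|\ge\frac32n_0+n_1$, and Lemma~\ref{triple} applies with $e=1$.
This gives $S\ge\frac52n_0+n_1$, unless $\psi_2=\psi_1=\psi_0$.
In that case $e_s(\psi_2)\ge1$, so $x^8\mid G_0$ by (\ref{glue}), and $8|\psi_3|\ge2n_0+n_1$.
If the common function is not constant, we add $4|\psi_0|\ge\frac45n$.
If it is constant then $x^{11}\mid G_0$, and $8|\psi_3|\ge\frac52n_0+n_1$.
This proves (\ref{goal}) in Case~2.

\subsubsection{Case 3: $\sigma\psi_3=\tau\psi_3=\psi_3$}

Now $\psi_3\in k(C_0)^{1/8}$, so $e_s(\psi_3)\ge\frac18$ for all $s$. Put $\chi=\pi^*\psi_3$.

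To compare $\chi$ with $\psi_2$, we use the map $\lambda:\X\to X_1(M)_W$ that sends $(E,P,Q)$ to
$E/\langle P\rangle$ with the image of $Q$. On $C_b$ the isogeny $E\to E/\langle P\rangle$ is
$V^bF^{3-b}$, where $V$ is Verschiebung. Since $FV=2$, the restriction $\lambda_b$ of $\lambda$ to
$C_b$ satisfies
\[ F^b\circ\lambda_b=\langle2\rangle^bF^{3-b}\circ\iota_b,\qquad\text{that is,}\qquad
   \lambda_b\circ\pi^b=F^3\circ\iota_b, \]
where $\iota_b:C_b\to C_0$ forgets $P$. Let $w$ be the pull-back under $\lambda$ of a parameter at
$\lambda(s)$, and let $w_b$ be its restriction to $C_b$. It follows that
\[ w_{b-1}=\pi^*w_b,\qquad v_s(w_b)=8/4^b, \]
and that $w_3$ is a uniformizer of $k(C_0)^{1/8}$ at $s$.

Let $s$ be good and write $\psi_3=\psi_3(s)+aw_3+a'w_3^2+O(x^{12})$ with $a,a'\in k$.
Modulo $2$, the function $f-\psi_3(s)-aw-a'w^2$ is represented by a series whose terms without $u$
are divisible by $x^{12}$. So this series is congruent to
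\[ u(b_0+b_1x+b_2x^2)+b_3u^2 \quad\text{modulo}\quad (x^{12},\,ux^3,\,u^2x,\,u^3) \]
for some $b_i\in k$. Applying $\pi^*$ to the expansion of $\psi_3$ gives
$\chi=\psi_3(s)+aw_2+a'w_2^2$ up to terms with $v_s\ge\frac32$. Restricting the series to
$C_2$, $C_1$ and $C_0$, we obtain
\begin{align}
\psi_2-\chi&=u(b_0+b_1x+b_2x^2)+(\text{terms with }v_s>\tfrac54),\label{E2}\\
\psi_1-\psi_3(s)&=aw_1+u(b_0+b_1x+b_2x^2)+b_3u^2+(\text{terms with }v_s>2),\label{E1}\\
\psi_0-\psi_3(s)&=b_0u+b_3u^2+(\text{terms with }v_s>2).\label{E0}
\end{align}
Recall that $v_s(x)=\frac18$ in (\ref{E2}) and $v_s(x)=\frac12$ in (\ref{E1}).

\medskip\noindent{\bf Case 3a: $\chi\ne\psi_2$.}
At good points $v_s(\psi_2-\chi)\ge1$ by (\ref{E2}). At fair points, (\ref{fair}) shows that
$\psi_2$ and $\chi$ have the same value and that both have $e_s\ge\frac12$. So
\[ 8|\psi_3|+2|\psi_2|=2\bigl(|\chi|+|\psi_2|\bigr)\ \ge\ 2n_0+n_1 . \]
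Adding (\ref{R}) gives (\ref{goal}), unless $\psi_1$ and $\psi_0$ are constant.
In that case $b_0=b_1=0$ by (\ref{E0}) and (\ref{E1}). Then $v_s(\psi_2-\chi)\ge\frac54$ at good
points, and $S\ge\frac52n_0+n_1$.

\medskip\noindent{\bf Case 3b: $\chi=\psi_2$.}
Put $\chi'=\pi^*\chi$. Then $S=|\chi'|+|\psi_1|+|\psi_0|$, and $e_s(\chi')\ge2$ for all $s$.
At good points (\ref{E2}) forces $b_0=b_1=b_2=0$, so $e_s(\psi_1),e_s(\psi_0)\ge2$.

If $\psi_1\ne\psi_0$ then $|\psi_1|+|\psi_0|\ge2n_0$ by Lemma~\ref{count}(a), and
$|\chi'|\ge\frac25n$ by (b). This gives (\ref{goal}).

Let $\psi_1=\psi_0$. Comparing (\ref{E1}) and (\ref{E0}) gives $a=0$, so $e_s(\chi')\ge4$ at good
points. At fair points, $\chi'$ and $\psi_0$ have the same value by (\ref{fair}), so
$v_s(\chi'-\psi_0)\ge1$ there. Three possibilities remain:
\begin{itemize}
\item $\psi_0$ is constant. Then $S=|\chi'|\ge4n_0+n_1$ by Lemma~\ref{count}(a).
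\item $\psi_0=\chi'$. Then $S=3|\chi'|\ge\frac35(4n_0+2n_1)$ by Lemma~\ref{count}(b).
\item $\psi_0$ is not constant and $\psi_0\ne\chi'$. Then $|\chi'|+|\psi_0|\ge2n_0+n_1$ by (a),
and $|\psi_1|=|\psi_0|\ge\frac25n_0$ by (b).
\end{itemize}
In each of them (\ref{goal}) holds. This proves the inequality in Proposition~\ref{r3}.

\subsubsection{Strictness for $M=11$}

Every branch of the proof that does not use Lemma~\ref{count}(b) gives
$S\ge\frac52n_0+n_1$, and hence $d\ge10n>48n/5$. The other branches apply (b) to $\psi_0$ or to
$\chi'$, and both lie in the perfect closure of $k(C_0)$. So $d=48n/5$ forces equality in (b) for
a non-constant $\psi$ in that field. Raising $\psi$ to a power $2^i$ with $i\in\Z$, we may assume
that $\psi$ is a separable function on $C_0$.

For $M=11$ the curve $C_0$ has genus $1$ and $n=5$. Equality in (b) then says that $\psi$ is
totally ramified at five points. The Riemann--Hurwitz formula gives
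$2\deg\psi\ge5(\deg\psi-1)$, so $\deg\psi=1$. This is impossible in genus $1$, which completes the
proof of Proposition~\ref{r3}. \qed

\medskip
Since $\mu(44)=720$, Proposition~\ref{r3} for $M=11$ and (\ref{pull}) give
\begin{equation}\label{44}
\gon_\Q(X_1(44))\ge13 .
\end{equation}

\subsection{Proof of Theorem~\ref{main}}

If $p^2\nmid N$ then $N$ divides $pM$ for some $M\ge5$ prime to $p$.
If $16\nmid N$ then $N$ divides $8M$ for some odd $M\ge5$.
So item~1 follows from (\ref{pull}), Proposition~\ref{r1} with $p=3$, and Proposition~\ref{r3}.
Item~2 follows from item~1 and Proposition~\ref{up}, because $11/720<1/60$.
Item~3 follows from item~1 and Proposition~\ref{r1} with $p=5$.
The statement over $\C$ follows from (\ref{pull}) and (\ref{goodred}) with $p=2$ or $p=3$. \qed

\begin{remark}
We do not know the best constant that is valid for every $N$. It is at most $1/72$, because
the Weber function $\eta(48z)/\eta(24z)$ has degree $\mu(1152)/72$ on $X_1(1152)$.
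The factor $72$ is familiar from the theory of class invariants \cite{BS}.
\end{remark}

\begin{question}
Is $\gon_\Q(X_1(N))\ge\mu(N)/72$ for all $N$?
\end{question}

Theorem~\ref{main} answers this for $144\nmid N$. We have no proof for the other levels.

\section{Points of degree 10, 11, and 12 on $X_1(N)$}\label{points}

\begin{theorem}\label{deg}
Let $10\le d\le12$ and $(N,d)\ne(33,11),(37,12)$. The levels $N$ for which $X_1(N)$ has infinitely
many places of degree $d$ over $\Q$ are exactly:
\begin{itemize}
\item for $d=10$: $N\in\{1,\ldots,36\}-\{29,31,35\}$.
\item for $d=11$: $N\in\{1,\ldots,30,32,34,36\}$.
\item for $d=12$: $N\in\{1,\ldots,36,38,40,42\}$.
\end{itemize}
\end{theorem}

The two excluded pairs remain undecided. Frey \cite{Frey} showed that a curve $C/\Q$ with a
rational point has finitely many places of degree $<\gon_\Q(C)/2$. With Theorem~\ref{main} this
covers the degrees below $\mu(N)/120$, which is not enough for the small levels of positive rank.
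For those we prove the following.

\begin{prop}\label{density}
\begin{enumerate}
\item Let $N\ge5$ and $p\nmid N$. Over any number field, $X_1(N)$ has finitely many places of
degree $<\frac{p-1}{12(p+1)^2}\mu(N)$. This bound is $\mu(N)/108$ for $p=2$ and $\mu(N)/96$ for $p=3$.
\item Over $\Q$, the curve $X_1(37)$ has finitely many places of degree $\le11$, and $X_1(43)$ has
finitely many places of degree $\le15$.
\end{enumerate}
\end{prop}

As in \cite{DHJO,NV}, we reduce modulo $p$ an abelian variety that parametrizes effective
divisors. There the reduction is excluded by a computation. Here we use the Hodge index theorem,
in the manner of the intersection-theoretic proof of Weil's bound.
Use the notation of Section~\ref{ss} with $M=N$, and let $J$ be the Jacobian of $C_0$.

\begin{lemma}\label{hodge}
Let $A$ be an abelian variety over $k$. Let $Y\subset A\times C_0$ be an irreducible divisor that
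is finite of degree $d$ over $A$ and dominates $C_0$. Then $n\le(p+1)^2d$.
If $(\pi^*)^2=-p^2$ on the image of the homomorphism $A\to J$, $a\mapsto[Y_a-Y_0]$, then
$n\le(p^2+1)d$.
\end{lemma}

\begin{proof}
Let $Y'=(1\times\pi)^*Y$. Its support is irreducible because $\pi$ is purely inseparable.
If this support were $Y$ then $\pi$ would permute the points of each $Y_a$, and $\pi^{d!}$ would
fix them. But $\pi^{d!}$ has finitely many fixed points and $Y$ dominates $C_0$.
So $\dim(Y\cap Y')<\dim A$, and there is an $a_0\in A$ with $Y_{a_0}\cap Y'_{a_0}=\emptyset$.
Since $Y$ contains no $A\times\{y\}$, there is also an $a_1$ with $Y_{a_0}\cap Y_{a_1}=\emptyset$.

Take a curve $B$ with a map to $A$ whose image contains $a_0$ and $a_1$. Let $Z,Z'$ be the
pull-backs of $Y,Y'$ to $B\times C_0$. They are finite over $B$ and disjoint above $a_0$, so they
have no common component. Translating the map $B\to A$ by $a_1-a_0$ gives a divisor that is
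algebraically equivalent to $Z$ and disjoint from $Z$ above $a_0$. Hence $Z^2\ge0$.

Let $D_1=\{{\rm pt}\}\times C_0$, $D_2=B\times\{{\rm pt}\}$ and $e=Z\cdot D_2$.
Then $e>0$ by the choice of $a_1$. For $s\in\Sigma$ we have $\pi(s)=s$, so $Z$ and $Z'$ cut out
the same divisor of degree $e$ on $B\times\{s\}$. This divisor is a subscheme of $Z\cap Z'$.
Therefore $Z\cdot Z'\ge ne$.

Up to numerical equivalence, write
\[ Z=eD_1+dD_2+H,\qquad Z'=eD_1+p^2dD_2+H', \]
where $H$ and $H'=(1\times\pi)^*H$ are orthogonal to $D_1$ and $D_2$.
Then $-H^2\le2de$ and $H'^2=p^2H^2$. By the Hodge index theorem, $H\cdot H'\le2pde$. So
\[ ne\ \le\ Z\cdot Z'=(p^2+1)de+H\cdot H'\ \le\ (p+1)^2de . \]

The class $H$ is determined, additively, by the homomorphism that $Z$ induces from the Jacobian of
$B$ to $J$. So under the extra hypothesis $(1\times\pi)^*H'=-p^2H$. Then
\[ p^2\,H\cdot H'=(1\times\pi)^*H\cdot(1\times\pi)^*H'=-p^2\,H'\cdot H . \]
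Hence $H\cdot H'=0$ and $n\le(p^2+1)d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{density}]
Suppose that there are infinitely many places of degree $d$. If $\gon_k(C_0)\le d$ then
$n\le(p^2+1)d$ by (\ref{goodred}). So assume that $\gon_k(C_0)>d$.
Then the $d$-th symmetric power of the curve embeds in ${\rm Pic}^d$, both in characteristic $0$
and over $k$. By Faltings' theorem \cite{Fal}, its image in characteristic $0$ contains a
translate of an abelian subvariety $A$ of positive rank. By properness, the image over $k$
contains a translate of the reduction of $A$. We obtain an effective divisor on $A_k\times C_0$,
finite of degree $d$ over $A_k$, whose fibres are not all equal. One of its components dominates
$C_0$, so Lemma~\ref{hodge} gives $n\le(p+1)^2d$. This proves item~1.

For item~2 take $p=2$, so that $n=57$ for $N=37$ and $n=77$ for $N=43$.
In both cases $J_1(N)$ has only one simple factor of positive rank over $\Q$. It comes from
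$J_0(N)$ and is the elliptic curve 37a or 43a, see \cite[Section~6]{CES} and \cite{DS,NV}.
We may take $A$ to be this factor. The curves $y^2+y=x^3-x$ and $y^2+y=x^3+x^2$ both have five
points over $\F_2$. So Frobenius and Verschiebung on $A_k$ satisfy $T^2+2T+2=0$, and hence
$T^4=-4$. The diamond operators act trivially on $A$, so $(\pi^*)^2=-4$ on $A_k$.

By Lemma~\ref{hodge}, each component that dominates $C_0$ has degree at least $n/9$ over $A_k$.
This means degree $\ge7$ for $N=37$ and degree $\ge9$ for $N=43$. If $d\le11$, respectively
$d\le15$, there is thus only one such component, and it has multiplicity one.
The other components have the form $A_k\times\{y\}$. So the homomorphism in Lemma~\ref{hodge} is
the reduction of the inclusion $A\to J_1(N)$, and $n\le5d$. This is false, since $57>5\cdot11$
and $77>5\cdot15$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{deg}]
We use the following results from \cite[Table~1 and Section~5]{DvH}.
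\begin{enumerate}
\item[(i)] A function of degree $d$ over $\Q$ gives infinitely many places of degree $d$.
The converse holds if $J_1(N)(\Q)$ is finite.
\item[(ii)] $J_1(N)(\Q)$ is finite for $N\le66$, $N\notin\{37,43,53,57,58,61,63,65\}$.
\item[(iii)] For $N\le40$ the $\Q$-gonality is at most $10$, except that it is $11$ for $N=29$,
$12$ for $N=31,35,38,40$, $14$ for $N=39$, and $18$ for $N=37$.
\item[(iv)] If $N\le40$, $10\le d\le12$, $d\ge\gon_\Q(X_1(N))$ and $(N,d)\ne(33,11)$, then
$X_1(N)$ has a function of degree $d$ over $\Q$.
\end{enumerate}
These settle all $N\le40$ other than $37$, and Proposition~\ref{density} settles $N=37$.
The level $N=42$ follows from (i), (ii) and $\gon_\Q(X_1(42))=12$ \cite{Mai}.
It remains to show that for all other $N>40$ there are finitely many places of degree $\le12$.
\begin{itemize}
\item $N$ as in (ii), $N\ne42$. If $N\ne44$ then $\mu(N)>720$, so the gonality exceeds $12$ by
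Theorem~\ref{main}. For $N=44$ use (\ref{44}). Now apply (i).
\item $N=43,53,57,58$. Apply Proposition~\ref{density}. Here $\mu(53)=1404$ and $\mu(57)=1440$
exceed $12\cdot108$, and $\mu(58)=1260$ exceeds $12\cdot96$.
\item $N=61,63,65$ or $N>66$. Then $\mu(N)>1440$. The gonality exceeds $24$, by
Theorem~\ref{main} if $144\nmid N$, and by (\ref{abr}) and $\mu(N)\ge6912$ otherwise.
So Frey's theorem applies. \qedhere
\end{itemize}
\end{proof}

\end{document}
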